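\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[BiLipschitz homogeneous geodesic spaces]{BiLipschitz homogeneous geodesic spaces need not be subFinsler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Berestovski\u\i's description of homogeneous geodesic spaces fails when isometries are replaced by biLipschitz maps. For every $L>1$ we construct a geodesic distance on the plane such that $L$-biLipschitz homeomorphisms move any point to any other, while no open set embeds biLipschitzly in a Euclidean space. This answers a question of Le Donne. We also construct a self-similar, uniformly biLipschitz homogeneous geodesic space that has non-integer Hausdorff dimension and is not a manifold. Hence the metric characterization of Carnot groups has no biLipschitz version either. Both spaces are Ahlfors regular and support a Poincar\'e inequality.
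\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question in metric geometry is how much structure a space must have if all its points look alike. When ``alike'' refers to isometries, the answer is known. Using the solution of Hilbert's fifth problem \cite{MZ}, Berestovski\u\i\ \cite{Ber} proved that a locally compact, finite-dimensional geodesic space with a transitive isometry group is a subFinsler homogeneous manifold. If the space also has one non-trivial dilation, it is a Carnot group \cite{LD-char}. These two theorems are the point of departure for the work of Le Donne and Ottazzi on isometries \cite{LO}; see \cite{CKLNO} for later developments.

Most of analysis on metric spaces is invariant under biLipschitz maps, and one would like to have both theorems in that category. This problem was taken up by Le Donne. In \cite{LD-surf} he asked whether every biLipschitz homogeneous geodesic surface is locally biLipschitz equivalent to the Euclidean plane, and he proved that such surfaces are locally doubling. In \cite{LD-smooth} he showed that a geodesic distance on a homogeneous manifold $G/H$ is locally biLipschitz equivalent to a subRiemannian one, provided that a transitive subgroup of the Lie group $G$ acts by locally biLipschitz maps. Freeman \cite{Freeman} proved that an Ahlfors $2$-regular quasisymmetric image of the plane is a biLipschitz image of the plane if it has a transitive \emph{group} of uniformly biLipschitz maps. Further rigidity results are in \cite{FLD}. Exotic biLipschitz homogeneous spaces were known among non-geodesic spaces, such as snowflake curves \cite{GH,Bishop}, and in infinite dimension \cite{Hohti}.

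In this paper we show that the biLipschitz versions of both theorems are false. They remain false if one adds the usual hypotheses of analysis on metric spaces, namely Ahlfors regularity and a Poincar\'e inequality.

\subsection{Statements of main results}

We call a metric space $X$ \emph{$L$-homogeneous} if for all $p,q\in X$ there is an $L$-biLipschitz homeomorphism of $X$ that sends $p$ to $q$. This is stronger than the local or non-uniform notions of biLipschitz homogeneity. The remaining terminology is recalled in Section \ref{notation}.

\begin{theorem}\label{plane}
For every $n\geq2$ and every $L>1$ there is a proper geodesic distance $d$ on $\R^n$, inducing the usual topology, with the following properties.
\begin{itemize}
\item[(i)] The space $(\R^n,d)$ is $L$-homogeneous.
\item[(ii)] It is Ahlfors $n$-regular and linearly contractible, and it supports a Poincar\'e inequality. If $n=2$, it is quasisymmetric to the Euclidean plane.
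\item[(iii)] No nonempty open subset embeds biLipschitzly in a uniformly convex Banach space.
\item[(iv)] No nonempty open subset is biLipschitz equivalent to an open subset of a subFinsler manifold.
\end{itemize}
\end{theorem}

The case $n=2$ answers the question of \cite{LD-surf} in the negative, and it shows that the group in Freeman's theorem cannot be replaced by a set of maps. Since $L$ may be arbitrarily close to $1$, Berestovski\u\i's theorem is not even stable in the biLipschitz sense.

One could still hope that biLipschitz homogeneous geodesic spaces are manifolds, or that their tangent cones are Carnot groups. Our second theorem rules out both.

\begin{theorem}\label{selfsimilar}
There is a proper geodesic space $(X,d)$, of topological dimension at most $2$, with the following properties.
\begin{itemize}
\item[(i)] It is $L$-homogeneous for some $L$.
\item[(ii)] It is isometric to $(X,10\,d)$.
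\item[(iii)] It is Ahlfors $Q$-regular with $Q=2+\log_{10}2$, and it supports a Poincar\'e inequality.
\item[(iv)] No nonempty open subset is a topological manifold.
\end{itemize}
\end{theorem}

Ahlfors regularity passes to tangent cones, and Carnot groups have integer Hausdorff dimension. Thus neither $X$ nor any of its tangent cones is biLipschitz equivalent to a Carnot group.

Apart from homogeneity, both constructions have well-known ancestors. The obstruction in Theorem \ref{plane}.(iii) is the iterated diamond of Laakso \cite{Laakso-plane}, see also \cite{LP}. Laakso used it to build an Ahlfors regular plane that embeds biLipschitzly in no Euclidean space. The space $X$ is an inverse limit of branched covers, in the tradition of \cite{Laakso-Q,CK,KS}. Our contribution is to make such spaces homogeneous, so that, for instance, a branch point cannot be told from a generic point.

The two theorems leave the following problem open.

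\begin{question}
Can an $L$-homogeneous geodesic manifold have non-integer Hausdorff dimension? Can an $L$-homogeneous geodesic surface have Hausdorff dimension larger than $2$?
\end{question}

\subsection{Structure of the paper}

The distance in Theorem \ref{plane} is a limit of conformal distances. Each weight differs from the previous one by a factor close to $1$, which varies on a much finer scale. In Section \ref{weights} we show that such a step preserves homogeneity as soon as it respects \emph{finitely many} maps. In Section \ref{lowering} we show how to insert a generation of diamonds while respecting any given finite set of maps.

The homogeneity in Theorem \ref{selfsimilar} has an arithmetic origin. A flip of a triangulation is realized by an element of ${\rm SL}_2(\Z)$, so it preserves the denominators of points. In Section \ref{flips} we deduce that flips lift to a whole tower of covers branched at points with prescribed denominators.

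The theorems are proved in Sections \ref{proofplane} and \ref{proofselfsimilar}, which are independent of each other. Section \ref{afterthoughts} contains some final comments.

\section{Preliminaries}

\subsection{General notation}\label{notation}

We write $A\approx B$ if $A/B$ lies between two positive constants. A metric space is \emph{Ahlfors $Q$-regular} if it has a Borel measure $\mu$ with $\mu(B(x,r))\approx r^Q$ for all $x$ and all radii $r$ up to the diameter. It \emph{supports a Poincar\'e inequality} if moreover there is $C$ such that
$$\inf_{c\in\R}\int_{B(x,r)}|f-c|\,d\mu\leq Cr\int_{B(x,Cr)}\Lip f\,d\mu$$
for all balls and all Lipschitz functions $f$. Here $\Lip f$ is the pointwise upper Lipschitz constant. The space is \emph{linearly contractible} if, for some $C$, every ball $B(x,r)$ is contractible inside $B(x,Cr)$. A distance $d$ on $\R^2$ is \emph{quasisymmetric} to the Euclidean one if $d(x,y)/d(x,z)\leq\omega(|x-y|/|x-z|)$ for some homeomorphism $\omega$ of $[0,\infty)$. We shall use the following result.

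\begin{theorem}[{\cite[Theorem B.10]{Semmes}}]\label{semmes}
A complete, Ahlfors $n$-regular, linearly contractible metric space homeomorphic to $\R^n$ supports a Poincar\'e inequality.
\end{theorem}

Our biLipschitz maps will be obtained as limits.

\begin{lemma}\label{limit}
Let $(X,d)$ be a proper metric space, let $p,q\in X$, and let $\eta_k\to0$. Suppose that $F_k:X\to X$ are maps with $\eta_k$-dense image such that $d(F_k(p),q)\leq\eta_k$ and
$$L^{-1}d(x,y)-\eta_k\leq d(F_k(x),F_k(y))\leq L\,d(x,y)+\eta_k,\qquad\forall x,y\in X.$$
Then some $L$-biLipschitz homeomorphism of $X$ sends $p$ to $q$.
\end{lemma}

\begin{proof}
By properness, the maps $F_k$ have a pointwise limit $F$ along a nonprincipal ultrafilter. It is $L$-biLipschitz and $F(p)=q$. Given $y\in X$, choose $x_k$ with $F_k(x_k)\to y$. The sequence $x_k$ is bounded, and $F$ sends its ultralimit to $y$.
\end{proof}

\subsection{Homogeneous weights}\label{weights}

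Let $\T=\R^2/\Z^2$ be the flat torus, with origin $o$ and distance $|x-y|$. On small subsets of $\T$ we use Euclidean coordinates. A \emph{graph} is a finite union of closed segments. A \emph{PL map} is an orientation-preserving homeomorphism of $\T$ that is affine on each triangle of some finite triangulation by Euclidean triangles. PL maps form a group and send graphs to graphs.

A \emph{weight} is a continuous function $u:\T\to\R$. It defines the geodesic distance $d_u(x,y):=\inf_\gamma\int_\gamma e^u$, where $\gamma$ ranges over the rectifiable (equivalently, polygonal) curves from $x$ to $y$. The \emph{distortion} of a PL map $s$ is
$$\dis_u(s):=\sup\big|u(s(x))-u(x)+\log|ds_x(\xi)|\big|,$$
where $x$ ranges over the interiors of the triangles and $\xi$ over the unit vectors. If $\dis_u(s)\leq a$, then $s$ is $e^a$-biLipschitz for $d_u$.

\begin{definition}[Homogeneous weights]\label{homweight}
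A weight $u$ is \emph{$a$-homogeneous} if for every $q\in\T$ there is a PL map $s$ such that $\dis_u(s)\leq a$ and
$$s(x)=q+e^{u(o)-u(q)}x\qquad\text{for all $x$ near $o$}.$$
\end{definition}

The point of the next lemma is that the error $C_0\eps$ is not \emph{added} to the distortion. Hence the lemma can be applied infinitely many times with the same $\eps$.

\begin{lemma}\label{finite}
There are absolute constants $C_0>0$ and $\eps_0\in(0,1/10]$ with the following property. Let $0<\eps\leq\eps_0$ and let $u$ be an $a$-homogeneous weight. Then there are a finite set $S$ of PL maps with $\dis_u\leq a$ and, for each $s\in S$, a closed square $D_s$ on which $s$ is a homothety, such that the following holds.

Let $u'$ be a weight with $|u'-u|\leq\eps$ and let $a'\geq C_0\eps$. Suppose that for each $s\in S$ there is a PL map $s'$ with $s'=s$ on $D_s$ and $\dis_{u'}(s')\leq a'$. Then $u'$ is $a'$-homogeneous.
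\end{lemma}

\begin{proof}
For each $q\in\T$ take $s$ as in Definition \ref{homweight}. Choose $D_s=[-\rho,\rho]^2$ so small that $s(x)=q+\kappa x$ on $D_s$, where $\kappa=e^{u(o)-u(q)}$, and that $u$ oscillates by at most $\eps$ on $D_s$ and on $s(D_s)$. By compactness, finitely many of the squares $s(\eps D_s)$ cover $\T$. Let $S$ consist of the corresponding maps.

Let $u'$ be as in the statement and let $p\in\T$. Pick $s\in S$ with $p\in s(\eps D)$, where $D=D_s$, and let $q,\kappa,\rho$ be as above. The number $\kappa':=e^{u'(o)-u'(p)}$ satisfies $|\log(\kappa'/\kappa)|\leq3\eps$. Cut the annulus between $\frac12D$ and $\partial D$ into four trapezoids, and cut each of them along a diagonal. Define $t:\T\to\T$ to be $s'$ outside the interior of $D$, to be $x\mapsto p+\kappa'x$ on $\frac12D$, and to be affine on the eight triangles.

The difference $t-s$ vanishes at the corners of $D$ and is $O(\eps\kappa\rho)$ at the corners of $\frac12D$. Therefore $\norm{dt-\kappa\,{\rm Id}}\leq C\eps\kappa$ on $D$, with $C$ absolute. Extend $t|_D$ to $\R^2$ by $x\mapsto q+\kappa x$. If $C\eps_0\leq1/2$, this extension is a small Lipschitz perturbation of a homothety, hence a homeomorphism. So $t$ maps $D$ homeomorphically onto $s(D)=s'(D)$, and $t$ is a PL map.

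For $x\in D$ we have $|u'(t(x))-u'(x)+\log\kappa|\leq4\eps$. Thus the distortion of $t$ with respect to $u'$ is at most $C_0\eps$ on $D$, with $C_0$ absolute, and at most $a'$ elsewhere. Near $o$ the map $t$ has the required form.
\end{proof}

\subsection{Lowering a weight along an orbit}\label{lowering}

If $S$ is a finite set of PL maps, we denote by $|g|$ the word length in the group generated by $S$. We set $S^N:=\{g:|g|\leq N\}$ and $S^NZ:=\bigcup_{g\in S^N}g(Z)$. We start with almost invariant cutoff functions.

\begin{lemma}\label{cutoff}
Let $Z\subset\T$ be compact and let $U$ be an open neighborhood of $S^NZ$. There is a continuous function $\chi:\T\to[0,1]$ such that $\chi=1$ on $Z$, $\chi=0$ outside $U$, and $|\chi\circ s-\chi|\leq1/N$ for all $s\in S$.
\end{lemma}

\begin{proof}
Take a continuous $\psi:\T\to[0,1]$ that equals $1$ on $Z$ and vanishes outside $\bigcap_{g\in S^N}g^{-1}(U)$. Set
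$$\chi(x):=\sup_g\big(\psi(g^{-1}(x))-|g|/N\big).$$
Then $\psi\leq\chi\leq1$, and only the finitely many $g\in S^N$ matter in the supremum. The last property holds because $|sg|$ and $|g|$ differ by at most $1$.
\end{proof}

We shall lower the weight on a chain of diamonds, and hence on its images under many maps. A non-conformal map can flatten the diamonds, and then the lowering would create a shortcut. To prevent this, we first make the maps conformal along a graph.

\begin{lemma}\label{straighten}
Let $u$ be a weight, $s$ a PL map, $E$ a graph, and $\eta>0$. Let $D$ be a square on which $s$ is a homothety. There is a PL map $s'$ such that $s'=s$ on $E\cup D$, $\dis_u(s')\leq\dis_u(s)+\eta$, and $s'$ is a similarity near each point of $E$, with finitely many exceptions.
\end{lemma}

\begin{proof}
Choose a fine triangulation on whose triangles $s$ is affine and in which $E$ and $D$ are subcomplexes. Let $I$ be a side of a triangle, and let $\Delta$ be the convex hull of $I$ and the barycenter of that triangle. Let $\sigma$ be the orientation-preserving similarity that agrees with $s$ on $I$. If $z$ is an interior point of $\Delta$ close to the midpoint of $I$, then $\sigma(z)$ is interior to $s(\Delta)$. Cut $\Delta$ into three triangles with vertex $z$. Let $s'$ be affine on each of them, with $s'(z)=\sigma(z)$ and $s'=s$ on $\partial\Delta$. Doing so for all $\Delta$ gives a PL map that agrees with $s$ on $D$ and on the $1$-skeleton.

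Near each interior point of $I$ we have $s'=\sigma$, on both sides of $I$. The ratio of $\sigma$ is $|ds(\xi)|$, where $\xi$ is a unit vector parallel to $I$. As $z$ tends to the midpoint of $I$, the differential of $s'$ on the two triangles not containing $I$ tends to $ds$, and $s'$ tends uniformly to $s$. The bound on the distortion follows.
\end{proof}

Fix $\eps\in(0,\eps_0]$ and define $\theta\in(0,\pi/4)$ by
$$\cos\theta=e^{-\eps}.$$
Let $\mathcal E$ be a finite family of segments, with union $|\mathcal E|$, and let $k$ be a large integer. Cut each segment into $k$ equal pieces. On each piece build the \emph{diamond} (rhombus) that has this piece as a diagonal and whose sides form the angle $\theta$ with it. We denote by $\mathcal E^{(k)}$ the family of the sides of all these diamonds.

\begin{lemma}\label{noshortcut}
Let $u$ be a weight and let $\eta>0$. Let $G$ be a finite set of PL maps, each of which is a similarity near all but finitely many points of $|\mathcal E|$. Then, for every large $k$, the graph $Y_k:=\bigcup_{g\in G}g(|\mathcal E^{(k)}|)$ has an open neighborhood $U$ such that
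$$d_{u-\eps\chi}\geq d_u-\eta$$
for every continuous $\chi:\T\to[0,1]$ that vanishes outside $U$.
\end{lemma}

\begin{proof}
The idea is to project curves onto the graph $E:=\bigcup_{g\in G}g(|\mathcal E|)$. Choose a finite set $V\subset E$ that cuts $E$ into disjoint open segments with endpoints in $V$, called edges. We require that $g(x)\in V$ whenever $x\in|\mathcal E|$ and $g\in G$ is not a similarity near $x$.

Let $\delta>0$. For each edge $I$ choose an open rhombus $R_I$ with diagonal $I$, so that these rhombi are disjoint from each other and from $V$. On $R_I$ take orthonormal coordinates $(t,h)$ with $I\subset\{h=0\}$, and set
$$\Pi_1(t,h):=\Big(t,\;h-\operatorname{sgn}(h)\min\big\{|h|,\,\delta\dist((t,h),\partial R_I)\big\}\Big).$$
Choose also disjoint discs, of a small radius $\varrho$, centered at the points of $V$. On each of them, with the center as origin, set
$$\Pi_2(x):=x-\frac{x}{|x|}\min\big\{|x|,\,\delta(\varrho-|x|)\big\}.$$
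Extend both maps by the identity. They are $(1+\delta)$-Lipschitz and move points by at most $\delta$. Near each point of an edge, $\Pi_1$ is the orthogonal projection onto that edge. Near each point of $V$, the map $\Pi:=\Pi_2\circ\Pi_1$ is constant.

Fix $g\in G$ and $J\in\mathcal E$. Each point of $J$ is the center of an open disc $\Omega$ of one of two kinds. Either $\Pi$ is constant on $g(\Omega)$, or $g$ is a similarity on $\Omega$ and $\Pi_1|_{g(\Omega)}$ is the orthogonal projection onto the line containing $g(J\cap\Omega)$. For $k$ large, each diamond built on $J$ lies in one of these discs. Hence, at each point of the image of one of its sides, $\Pi$ multiplies speeds along that image by at most $(1+\delta)\cos\theta$.

Let $\gamma$ be a Lipschitz curve. At almost every time at which $\gamma$ lies on a given segment, its velocity is parallel to that segment. Therefore
$$|(\Pi\circ\gamma)'|\leq(1+\delta)^2\,e^{-\eps\mathbf 1_{Y_k}(\gamma)}\,|\gamma'|\qquad\text{almost everywhere}.$$
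Recall that $u$ is uniformly continuous and that $\Pi$ moves points by at most $2\delta$. Taking $\delta$ small and then $k$ large, we obtain
\begin{equation}\label{singular}
\int_\gamma e^{u-\eps\mathbf 1_{Y_k}}\geq d_u(x,y)-\eta/2
\end{equation}
for all $x,y\in\T$ and all rectifiable curves $\gamma$ from $x$ to $y$.

Fix such a $k$. Let $\chi_i:\T\to[0,1]$ be continuous functions, each equal to $1$ near $Y_k$, that decrease to $\mathbf 1_{Y_k}$. It suffices to show that $d_{u-\eps\chi_i}\geq d_u-\eta$ for some $i$. Otherwise there are curves $\gamma_i$, with endpoints $x_i,y_i$, such that $\int_{\gamma_i}e^{u-\eps\chi_i}<d_u(x_i,y_i)-\eta$. Their lengths are bounded, so a subsequence, parametrized with constant speed, converges to a curve $\gamma$ from some $x$ to some $y$. By lower semicontinuity of length and monotonicity of the $\chi_i$, we have $\int_\gamma e^{u-\eps\chi_l}\leq d_u(x,y)-\eta$ for every $l$. Letting $l\to\infty$ contradicts \eqref{singular}.
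\end{proof}

\subsection{Flips and branched covers}\label{flips}

Let $\Lambda=\Z+e^{i\pi/3}\Z$ be the vertex set of the tiling of $\C$ by unit equilateral triangles. Let $\Gamma$ be the group of orientation-preserving isometries of the tiling. The quotient $O:=\C/\Gamma$ is a topological sphere, and we denote by $\beta:\C\to O$ the projection. Consider the $\Gamma$-invariant set
$$P_0:=\tfrac15\Lambda\setminus\Lambda.$$
Its points have trivial stabilizers, so $\beta$ is a local homeomorphism near them and $\beta(P_0)$ consists of $24/6=4$ points. Let
$$\pi:\tilde O\to O$$
be the double cover branched exactly over these four points.

A \emph{triangulated surface} is an oriented surface $\Sigma$, possibly with boundary, obtained from unit equilateral triangles by gluing pairs of sides isometrically. Two sides or two vertices of the same triangle may be identified. Each triangle is mapped onto a triangle of the tiling by an orientation-preserving isometry, which is unique up to $\Gamma$. For $n\geq0$ the map $z\mapsto\beta(10^nz)$ is $\Gamma$-invariant, so it induces a continuous map $\beta_n:\Sigma\to O$. We define
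$$\Sigma^{[k]}:=\{(x,y_0,\dots,y_{k-1})\in\Sigma\times\tilde O^k\mid\pi(y_n)=\beta_n(x)\text{ for }0\leq n<k\}.$$
The \emph{decimal subdivision} of $\Sigma$ is its subdivision into equilateral triangles of side $1/10$.

A \emph{flip} replaces an edge shared by two distinct triangles with the other diagonal of the quadrilateral that they form.

\begin{theorem}[\cite{Hatcher}]\label{hatcher}
Any two triangulations of a compact connected surface that have the same vertex set are related by finitely many flips, up to an isotopy fixing the vertices and the boundary.
\end{theorem}

\begin{proposition}\label{lift}
Let $\Sigma$ and $\Sigma_*$ be compact connected triangulated surfaces. Let $h:\Sigma\to\Sigma_*$ be an orientation-preserving homeomorphism that maps the vertex set onto the vertex set and is isometric on each boundary edge. Then there is an orientation-preserving piecewise affine homeomorphism $\phi:\Sigma\to\Sigma_*$, equal to $h$ on $\partial\Sigma$, such that
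\begin{itemize}
\item[(i)] $\phi$ is a bijection between the vertex sets of the decimal subdivisions;
\item[(ii)] for every $k$, the map $\phi$ is covered by a homeomorphism $\phi^{[k]}:\Sigma^{[k]}\to\Sigma_*^{[k]}$ that satisfies $\phi^{[k]}(x,y)=(h(x),y)$ whenever $x\in\partial\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
We first treat one flip. Let $R$ be a rhombus made of two triangles of the tiling, with vertices $a,b,c,d$ in counterclockwise order and interior edge $ac$. Let $R_*$ be another one, with vertices $a_*,b_*,c_*,d_*$ and interior edge $b_*d_*$. The affine map $\phi:R\to R_*$ matching the vertices is isometric on the four sides. It extends to an affine bijection of $\Lambda$, so it preserves $\frac1N\Lambda$ for every integer $N\geq 1$. In particular it preserves $\frac1{10}\Lambda$ and each set $10^{-n}P_0$ with $n\geq0$.

Glue one extra triangle to each side of $R$, obtaining an abstract triangulated disc $R^+$. Do the same for $R_*$, and extend $\phi$ isometrically to the extra triangles. Fix $n\geq0$ and consider the two branched double covers of $R^+$
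$$\{(x,y)\mid\pi(y)=\beta_n(x)\}\qquad\text{and}\qquad\{(x,y)\mid\pi(y)=\beta_n(\phi(x))\}.$$
They have the same branch points, and over the extra triangles they are identical. The branch points that lie in $R$ are interior to $R^+$, since they are not vertices. Hence at each point of $R$, branched or not, there are exactly two germs of isomorphisms from the first cover to the second. These germs form an unbranched double cover of $R$, which is trivial because $R$ is simply connected.

At each point of $\partial R$, exactly one of the two germs is the identity over the extra triangles. This defines a continuous section over $\partial R$. As $\partial R$ is connected, the section extends to $R$. We get an isomorphism between the two covers over $R$ that is the identity over $\partial R$. The product of these isomorphisms for $0\leq n<k$ is a homeomorphism $R^{[k]}\to R_*^{[k]}$ that covers $\phi$ and does not change $y$ over $\partial R$.

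Now flip an edge of an arbitrary triangulated surface, and make the two new triangles equilateral. Use the maps just constructed on the rhombus, and the identity on the other triangles. They respect all identifications along the sides of the rhombus, because there they preserve both arclength and $y$. So (i) and (ii) hold for a single flip.

Finally, apply Theorem \ref{hatcher} to the triangulation of $\Sigma$ and to the pull-back by $h$ of that of $\Sigma_*$. After finitely many flips, $\Sigma$ becomes isometric to $\Sigma_*$ by an orientation-preserving isomorphism of triangulations that equals $h$ on the boundary. Such an isometry commutes with every $\beta_n$. We let $\phi$ be the composition of all these maps.
\end{proof}

A \emph{standard disc} is a triangulated closed disc with one interior vertex and twelve boundary vertices, one of which is marked. It has twelve triangles, so there are finitely many standard discs up to isomorphism. For two standard discs $D$ and $D_*$ we denote by $h_{D,D_*}:\partial D\to\partial D_*$ the homeomorphism that preserves arclength, orientation, and the marked vertex.

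The double cover $D^{[1]}\to D$ is branched over vertices of the decimal subdivision. Over a branch point on $\partial D$ it consists of two half discs that touch at one point. Separate these pairs of half discs, lift the decimal subdivision, and rescale by $10$. We obtain a triangulated surface $D'$, which is connected because there are branch points in the interior of $D$. The map $\beta_n$ of $D'$ is the pull-back of the map $\beta_{n+1}$ of $D$.

\begin{lemma}\label{annulus}
There is a constant $L$ with the following property. Let $D,D_*$ be standard discs. Let $C,C_*$ be standard discs that are subcomplexes of the interiors of $D'$ and $D_*'$, respectively.
\begin{itemize}
\item[(i)] The map $h_{D,D_*}$ extends to a homeomorphism $D\to D_*$ that is piecewise affine with $L$-biLipschitz pieces.
\item[(ii)] Let $k\geq1$. Let $A$ be the set of points of $D^{[k]}$ that do not lie over the interior of $C$, and define $A_*$ likewise. There is a homeomorphism $A\to A_*$, piecewise affine with $L$-biLipschitz pieces, that is given by
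\begin{align*}
(x,y_0,y_1,\dots)&\mapsto(h_{D,D_*}(x),y_0,y_1,\dots)&&\text{over }\partial D,\\
(x,y_0,y_1,\dots)&\mapsto(h_{C,C_*}(x,y_0),y_1,\dots)&&\text{over }\partial C.
\end{align*}
\end{itemize}
Here the covers carry the lifted flat metrics.
\end{lemma}

\begin{proof}
Extend $h_{D,D_*}$ to a homeomorphism that matches the interior vertices. Proposition \ref{lift} gives a piecewise affine extension $\phi$, which is the map in (i). The lift $\phi^{[1]}$ induces an orientation-preserving homeomorphism $h:D'\to D_*'$ that is a bijection on vertices and is isometric on boundary edges.

We modify $h$ away from $\partial D'$. Two orientation-preserving embeddings of a disc in the interior of a connected surface differ by a compactly supported homeomorphism. So we may assume that $h(C)=C_*$ and that $h=h_{C,C_*}$ on $\partial C$. The surfaces $\Sigma:=D'\setminus\operatorname{int}C$ and $\Sigma_*:=D_*'\setminus\operatorname{int}C_*$ are connected and have the same number of interior vertices. After a further modification in the interior of $\Sigma$, we may assume that $h$ matches these vertices.

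Proposition \ref{lift}, applied to $h|_\Sigma$, gives a piecewise affine map $\psi:\Sigma\to\Sigma_*$ and its lift $\psi^{[k-1]}$. Up to scale, $A$ is obtained from $\Sigma^{[k-1]}$ by rejoining the points that were separated over $\partial D$. The map $\psi^{[k-1]}$ has the stated form over $\partial D$ and $\partial C$. In particular it respects these identifications and descends to a homeomorphism $A\to A_*$.

The affine pieces of this homeomorphism are lifts of those of $\psi$, so their biLipschitz constants do not depend on $k$. Since there are finitely many configurations $(D,C,D_*,C_*)$, one constant $L$ works for all of them.
\end{proof}

\section{Homogeneous spaces that are not subFinsler}

\subsection{A homogeneous distance on the plane}\label{proofplane}

Fix $\eps\in(0,\eps_0]$ such that $e^{4C_0\eps}\leq L$, where $L$ is the constant in Theorem \ref{plane}. Set $a_j:=(2-2^{-j})C_0\eps$.

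\begin{proposition}\label{sequence}
There are weights $u_j$, finite families of segments $\mathcal E_j$, integers $k_j$, and radii $r_j>0$, with $u_0=0$, $r_0=1$, and $r_{j+1}\leq r_j/2$, such that the following holds for all $j\geq0$. We write $d_j:=d_{u_j}$ and $\eta_j:=10^{-j-2}r_j$.
\begin{itemize}
\item[(a)] The weight $u_j$ is $a_j$-homogeneous.
\item[(b)] If $|x-y|\leq r_j$, then $|u_j(x)-u_j(y)|\leq2^{-j}$.
\item[(c)] Every flat disc of radius $r_j$ contains a segment of $\mathcal E_j$.
\item[(d)] We have $u_j-\eps\leq u_{j+1}\leq u_j$ and $d_j-\eta_j\leq d_{j+1}\leq d_j$. The set $\{u_{j+1}\neq u_j\}$ has area at most $\eta_j^2$.
\item[(e)] We have $\mathcal E_j^{(k_j)}\subset\mathcal E_{j+1}$, and $u_{j+1}=u_j-\eps$ on $|\mathcal E_j^{(k_j)}|$. Both diagonals of each diamond of $\mathcal E_j^{(k_j)}$ have length in $(r_{j+1},r_j]$.
\end{itemize}
\end{proposition}

\begin{proof}
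The weight $u_0$ is $a_0$-homogeneous by means of translations. Let $\mathcal E_0$ consist of one short segment. Suppose that $u_j$, $\mathcal E_j$, and $r_j$ have been chosen.

Let $S$ and the squares $D_s$ be given by Lemma \ref{finite} for $u_j$. Choose $N$ with $2\eps/N\leq a_{j+1}-a_j$. Apply Lemma \ref{straighten} to each $s\in S$, with the square $D_s$, the graph $E:=S^N|\mathcal E_j|$, and $\eta=\eps/N$. Let $S'$ be the set of the resulting maps $s'$.

We claim that every $g\in(S')^N$ is a similarity near all but finitely many points of $|\mathcal E_j|$. Take a word of length at most $N$ in $S^{\pm1}$ and apply its letters in turn to a point of $|\mathcal E_j|$. All the points obtained lie in $E$. Since $s'=s$ on $E$, the corresponding word in $(S')^{\pm1}$ produces the same points. Each $s'$ is a similarity near all but finitely many points of $E$, and the claim follows.

We can therefore apply Lemma \ref{noshortcut} to $u_j$ and $\mathcal E_j$, with $G=(S')^N$ and $\eta=\eta_j$. Take $k_j$ so large that the lemma applies and all diagonals have length at most $r_j$. Shrink the neighborhood $U$ of the graph $Y_{k_j}$ so that its area is at most $\eta_j^2$. Let $\chi$ be given by Lemma \ref{cutoff} for $S'$, $Z=|\mathcal E_j^{(k_j)}|$, and $U$. Set
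$$u_{j+1}:=u_j-\eps\chi.$$
Then (d) holds. For $s\in S$ we have
$$\dis_{u_{j+1}}(s')\leq\dis_{u_j}(s')+\eps/N\leq a_j+2\eps/N\leq a_{j+1},$$
so $u_{j+1}$ is $a_{j+1}$-homogeneous by Lemma \ref{finite}. Finally, choose $r_{j+1}\leq r_j/2$ small enough for (b) and (e). Obtain $\mathcal E_{j+1}$ from $\mathcal E_j^{(k_j)}$ by adding finitely many segments, so that (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By (d), the distances $d_j$ decrease uniformly to a pseudodistance $d$ on $\T$. Define
$$H(x,r):=e^{u_j(x)}r\qquad\text{for }r_{j+1}<r\leq r_j.$$
We claim that
\begin{equation}\label{estimate}
\tfrac14H(x,|x-y|)\leq d(x,y)\leq4H(x,|x-y|),\qquad\forall x\neq y.
\end{equation}
Let $r=|x-y|\in(r_{j+1},r_j]$. Every curve from $x$ to $y$ has an initial arc of length $r$ in the closed disc of radius $r$ about $x$. So (b) gives $e^{-1}H(x,r)\leq d_j(x,y)\leq eH(x,r)$, and the upper bound follows. Moreover
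$$d(x,y)\geq d_{j+1}(x,y)-\sum_{i>j}\eta_i\geq e^{-1-\eps}H(x,r)-10^{-j-2}r.$$
Since $\eps\leq1/10$ and $H(x,r)\geq e^{-j\eps}r$, we get the lower bound.

Thus $d$ is a distance. It is at most the flat distance, so by compactness it induces the usual topology. It is geodesic, being a uniform limit of geodesic distances on a compact space.

\smallskip
\emph{Homogeneity.} Let $q\in\T$. By (a), for every $j$ there is a homeomorphism that sends $o$ to $q$ and is $e^{2C_0\eps}$-biLipschitz for $d_j$. By Lemma \ref{limit} there is one for $d$. Composing one such map with the inverse of another, we see that $(\T,d)$ is $L$-homogeneous.

Lift $d$ to a length distance on $\R^2$, still denoted by $d$. It is proper and geodesic. The $L$-biLipschitz homeomorphisms of $\T$ lift to $L$-biLipschitz homeomorphisms, and the integer translations are isometries. This proves (i) for $n=2$.

\smallskip
\emph{Regularity.} Set $H(x,r):=r$ for $r>1$. The covering map is isometric on balls of a fixed radius, and at large scales $d$ is comparable with the Euclidean distance because it is $\Z^2$-periodic. Hence $d(x,y)\approx H(x,|x-y|)$ on $\R^2$. From (d) and $r_{j+1}\leq r_j/2$ we get
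$$\frac Rr\leq\frac{H(x,R)}{H(x,r)}\leq2\Big(\frac Rr\Big)^2,\qquad0<r\leq R.$$
It follows that $d$ is quasisymmetric to the Euclidean distance. It also follows that for each $x$ and $\rho>0$ there is $r$ such that $H(x,r)\approx\rho$ and
\begin{equation}\label{balls}
B_{\rm Eucl}(x,r/C)\subset B_d(x,\rho)\subset B_{\rm Eucl}(x,Cr)\subset B_d(x,C'\rho),
\end{equation}
with uniform constants. In particular $(\R^2,d)$ is linearly contractible.

Let $\mu$ be the decreasing limit of the periodic measures $e^{2u_j}dx$. Let $B$ be the Euclidean disc with center $x$ and radius $r\in(r_{j+1},r_j]$. By (d),
$$\int_Be^{2u_{j+1}}-9\sum_{i>j}\eta_i^2\leq\mu(B)\leq\int_Be^{2u_j},$$
where the factor $9$ bounds the multiplicity of the projection of $B$ to $\T$. By (b), the left integral is at least $e^{-3}H(x,r)^2$ and the right one is at most $\pi e^2H(x,r)^2$. The error term is at most $10^{-2j-4}r^2\leq10^{-4}H(x,r)^2$. Hence $\mu(B)\approx H(x,r)^2$. By periodicity the same holds for $r>1$. In view of \eqref{balls}, the space $(\R^2,d)$ is Ahlfors $2$-regular. Theorem \ref{semmes} completes the proof of (ii) for $n=2$.

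\smallskip
\emph{Non-embeddability.} Here we follow Laakso's argument. It suffices to work in $\T$. Suppose that $f$ maps a nonempty open set $\Omega\subset\T$ to a uniformly convex Banach space, with
$$d(x,y)\leq\norm{f(x)-f(y)}\leq Kd(x,y).$$
The \emph{children} of a segment of $\mathcal E_j$ are the sides of the $k_j$ diamonds built on it. All its descendants lie within flat distance $2r_j$ of it. By (c), some segment $I_0\in\mathcal E_{j_0}$ lies in $\Omega$ together with all its descendants. For $j\geq j_0$ let
$$\sigma_j:=\max_{[x,y]}\frac{\norm{f(x)-f(y)}}{\int_{[x,y]}e^{u_j}},$$
where $[x,y]\in\mathcal E_j$ ranges over the descendants of $I_0$ of generation $j-j_0$. Since $d\leq d_j$, we have $0<\sigma_j\leq K$.

By the triangle inequality, one of the $k_j$ pieces $[a,c]$ of a maximizing segment satisfies
$$\norm{f(a)-f(c)}\geq\sigma_j\ell_j,\qquad\text{where }\ell_j:=\int_{[a,c]}e^{u_j}.$$
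Let $b,b'$ be the other two vertices of the diamond built on $[a,c]$. Each side has flat length $e^\eps|a-c|/2$. By (b) and (e), its length for the weight $u_{j+1}$ is at most $e^{2^{-j}}\ell_j/2$. Therefore
$$\max\{\norm{f(b)-f(a)},\norm{f(c)-f(b)}\}\leq\sigma_{j+1}e^{2^{-j}}\ell_j/2,$$
and likewise for $b'$. In particular $\sigma_{j+1}\geq e^{-2^{-j}}\sigma_j$, so $\sigma_j$ converges to some $\sigma\in(0,K]$.

As $j\to\infty$, the vectors $f(b)-f(a)$ and $f(c)-f(b)$ have norm at most $(\sigma+o(1))\ell_j/2$, while their sum has norm at least $(\sigma-o(1))\ell_j$. By uniform convexity their difference $2f(b)-f(a)-f(c)$ is $o(\ell_j)$. The same holds for $b'$, whence $d(b,b')=o(\ell_j)$. On the other hand, (e), \eqref{estimate}, and (b) give
$$d(b,b')\geq\tfrac14e^{u_j(b)}|a-c|\tan\theta\geq\frac{\tan\theta}{4e}\,\ell_j.$$
This contradiction proves (iii) for $n=2$.

\smallskip
\emph{Conclusion.} For $n>2$ take the $\ell^2$-product of $(\R^2,d)$ with the Euclidean space $\R^{n-2}$. It is proper, geodesic, $L$-homogeneous, Ahlfors $n$-regular, and linearly contractible, so Theorem \ref{semmes} applies again. Each nonempty open subset contains an isometric copy of a nonempty open subset of $(\R^2,d)$, so (iii) holds.

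Finally, suppose that a nonempty open subset is biLipschitz equivalent to an open subset $W$ of a subFinsler manifold, with horizontal distribution $\Delta$. Then $W$ has topological and Hausdorff dimension $n$. After shrinking $W$, we may assume that the flag $\Delta=\Delta^1\subset\Delta^2\subset\cdots$ generated by brackets has constant ranks. By \cite{Mitchell}, the Hausdorff dimension of $W$ is $\sum_ii\,\operatorname{rank}(\Delta^i/\Delta^{i-1})$, where $\Delta^0=0$. This equals $n$ only if $\Delta$ is the whole tangent bundle. In that case $W$ is locally biLipschitz equivalent to $\R^n$, contrary to (iii). This proves (iv).
\end{proof}

\subsection{A self-similar homogeneous space}\label{proofselfsimilar}

We use the notation of Section \ref{flips}. For $n\in\Z$ set $P_n:=10^{-n}P_0$. Then
\begin{equation}\label{levels}
P_n\subset2\cdot10^{-n-1}\Lambda\qquad\text{and}\qquad P_n\cap10^{-n}\Lambda=\emptyset.
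\end{equation}
In particular the sets $P_n$ are pairwise disjoint.

Fix a continuous section $\tau$ of $\pi$ near $\beta(0)$. For $m\in\Z$, let $X_m$ be the set of pairs $(z,(y_n)_{n<m})$, with $z\in\C$ and $y_n\in\tilde O$, such that
$$\pi(y_n)=\beta(10^nz)\ \text{ for all }n<m,\qquad y_n=\tau(\beta(10^nz))\ \text{ for all }n\ll0.$$
Let $B\subset\C$ be bounded and open, and let $l<m$ be sufficiently negative. The points with $z\in B$ and $y_n=\tau(\beta(10^nz))$ for all $n<l$ form a subset of $B\times\tilde O^{m-l}$. We use these subsets as open charts of $X_m$.

The coordinate $y_n$ branches exactly over $P_n$. As these sets are disjoint, $X_m$ is a surface, and $X_m\to\C$ is a branched covering with local degree $2$ over $\bigcup_{n<m}P_n$ and local degree $1$ elsewhere. Let $\iota_n$ be the involution that replaces $y_n$ with the other point of its $\pi$-fiber. Every point of $\C$ is within distance $10^{-n}/5$ of $P_n$, and $\iota_n$ fixes the points over $P_n$. Hence every point $x$ is joined to $\iota_n(x)$ by a path whose projection to $\C$ has length at most $\frac2510^{-n}$. Two points of $X_m$ over the same $z$ differ in finitely many coordinates, so $X_m$ is connected.

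Let $d_m$ be the length distance of the lifted flat metric on $X_m$. By \eqref{levels}, the tiling with vertex set $10^{-m}\Lambda$ lifts to a triangulation of $X_m$ whose vertices have valence $6$ or $12$. In particular $(X_m,d_m)$ is proper and geodesic. After rescaling by $10^m$, it is a triangulated surface in the sense of Section \ref{flips}, and
\begin{equation}\label{tower}
X_{m+k}=X_m^{[k]}.
\end{equation}

Let $X$ be the inverse limit of the surfaces $X_m$ as $m\to+\infty$, and regard each $d_m$ as a pseudodistance on $X$. Lifting paths, we find $d_m\leq d_{m+1}\leq d_m+\frac2510^{-m}$. Hence $d:=\lim d_m$ is a distance on $X$, and
\begin{equation}\label{approx}
d_m\leq d\leq d_m+\tfrac49\,10^{-m}.
\end{equation}
So $d$ induces the inverse limit topology, and $X$ is proper. It has approximate midpoints, hence it is geodesic. Its compact subsets are inverse limits of compact subsets of surfaces, so its topological dimension is at most $2$.

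The next lemma says that branch points and regular points have neighborhoods of the same kind.

\begin{lemma}\label{discs}
For every $p\in X$ there are subcomplexes $D_m(p)\subset X_m$, for $m\in\Z$, that are standard discs after rescaling, with the following properties. The disc $D_{m+1}(p)$ lies over the interior of $D_m(p)$, and the preimage $U_m(p)\subset X$ of $D_m(p)$ satisfies
$$B(p,10^{-m}/4)\subset U_m(p)\subset B(p,3\cdot10^{-m}).$$
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $X_m$ within distance $10^{-m}/\sqrt3$ of the projection of $p$.

If $v$ has valence $12$, let $D_m(p)$ be the union of the twelve triangles around $v$. In this case $v$ lies over $P_n$ for some $n<m$. By \eqref{levels}, the closed hexagon below $D_m(p)$ contains no other point of $P_n$. So $y_n$ distinguishes the two sheets away from $v$, and $D_m(p)$ is an embedded disc.

If $v$ has valence $6$, let $D_m(p)$ consist of the six triangles around $v$ and of the six triangles adjacent to them along their outer sides. It projects bijectively onto a six-pointed star in $\C$, so it is an embedded disc as well.

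In both cases there are twelve boundary vertices and one interior vertex. We mark any boundary vertex. The disc contains the $d_m$-ball of radius $\frac{\sqrt3}210^{-m}$ about $v$, and it is contained in the closed ball of radius $\sqrt3\cdot10^{-m}$. The assertions now follow from \eqref{approx} and the inequalities
$$\tfrac1{\sqrt3}+\tfrac1{10}\big(\tfrac1{\sqrt3}+\sqrt3\big)<\tfrac{\sqrt3}2,\qquad\tfrac1{\sqrt3}+\tfrac14<\tfrac{\sqrt3}2,\qquad\tfrac1{\sqrt3}+\sqrt3+\tfrac49<3.$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfsimilar}]
\emph{Homogeneity.} Let $p,q\in X$ and $k\in\Z$. For $m<k$, let $A_m(p)$ be the set of points of $X_k$ that lie over $D_m(p)$ but not over the interior of $D_{m+1}(p)$. By Lemma \ref{discs}, the sets $A_m(p)$ and the disc $D_k(p)$ form a locally finite closed cover of $X_k$. Only consecutive members of this cover meet, and they do so over the curves $\partial D_m(p)$. The same holds for $q$.

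By \eqref{tower}, Lemma \ref{annulus} provides homeomorphisms $A_m(p)\to A_m(q)$ and $D_k(p)\to D_k(q)$. Over $\partial D_m(p)$, both of the maps defined there are given by
$$(x,y_m,\dots,y_{k-1})\mapsto(h_{D_m(p),D_m(q)}(x),y_m,\dots,y_{k-1}).$$
So the maps fit together into a homeomorphism of $X_k$. It is piecewise affine with $L$-biLipschitz pieces, hence $L$-biLipschitz for the length distance $d_k$. Let $F_k:X\to X$ be any map that covers it. Then $F_k(p)\in U_k(q)$. By \eqref{approx} and Lemma \ref{discs}, the maps $F_k$ satisfy the hypotheses of Lemma \ref{limit} as $k\to+\infty$. This proves (i).

\smallskip
\emph{Self-similarity.} The map $(z,(y_n)_n)\mapsto(10z,(y_{n+1})_n)$ sends $X_{m+1}$ bijectively onto $X_m$ and multiplies lengths by $10$. Passing to the limit gives (ii).

\smallskip
\emph{Regularity.} Let $\mu_m$ be $2^{-m}$ times the area measure of $X_m$. The fiber of $X$ over a point of $X_m$ with first coordinate $z$ is $\prod_{n\geq m}\pi^{-1}(\beta(10^nz))$. Give it the product of the uniform probability measures. Integrating against $\mu_m$, we obtain a measure $\mu$ on $X$ that does not depend on $m$. A standard disc has twelve triangles, so
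$$\mu(U_m(p))=3\sqrt3\cdot2^{-m}10^{-2m}=3\sqrt3\cdot10^{-mQ}.$$
By Lemma \ref{discs}, the space $X$ is Ahlfors $Q$-regular.

Let $f$ be a Lipschitz function on $X$ and let $g=\Lip f$. Let $f_k$ and $g_k$ be their averages over the fibers of $X\to X_k$. Consider a segment $\gamma$ in $X_k$ whose projection to $\C$ avoids the countable set $\bigcup_nP_n$. It has a unique lift to $X$ from each point of the initial fiber, and this lift has the same length as $\gamma$. The resulting bijections between fibers preserve the measures. Hence the oscillation of $f_k$ along $\gamma$ is at most $\int_\gamma g_k$. This applies to almost all segments in any given direction, so $f_k$ is a Sobolev function with $|\nabla f_k|\leq g_k$ almost everywhere.

Let $\Delta$ be a triangle of $X_k$ and let $\Delta'$ be its preimage in $X_{k+1}$. Since $\Delta$ has branch points in its interior, the $200$ triangles of $\Delta'$ are connected to each other through edges. So the classical Poincar\'e inequality holds on $\Delta'$. As $f_k$ is the average of $f_{k+1}$ over the two sheets, we get
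$$\int_{\Delta'}|f_{k+1}-f_k|\,d\mu_{k+1}\leq2\inf_c\int_{\Delta'}|f_{k+1}-c|\,d\mu_{k+1}\leq C\,10^{-k}\int_{\Delta'}g_{k+1}\,d\mu_{k+1}.$$
Let $U=U_m(p)$. Summing over the triangles that lie over $D_m(p)$, we find
$$\int_U|f_{k+1}-f_k|\,d\mu\leq C\,10^{-k}\int_Ug\,d\mu,\qquad\forall k\geq m.$$
The classical inequality on $D_m(p)$ gives $\inf_c\int_U|f_m-c|\,d\mu\leq C\,10^{-m}\int_Ug\,d\mu$. Since $f_k\to f$ uniformly, adding these estimates yields
$$\inf_c\int_U|f-c|\,d\mu\leq3C\,10^{-m}\int_Ug\,d\mu.$$
By Lemma \ref{discs}, this is the Poincar\'e inequality, and (iii) is proved.

\smallskip
\emph{Topology.} Newman's theorem \cite{Dress} states that, on a connected metrized manifold, the maximal displacements of the non-trivial involutions are bounded below by a positive constant. Suppose that a ball $B(p,2r)$ is a manifold, and take $m$ with $10^{-m}<r$. The involutions $\iota_n$ with $n\geq m$ generate a group of isometries of $X$. By \eqref{approx}, its elements move points by less than $r$. The union of the images of $B(p,r)$ under this group is therefore a connected invariant open subset of $B(p,2r)$. Each $\iota_n$ with $n\geq m$ acts non-trivially on it, since it only fixes points over $P_n$, and its displacement is at most $10^{-n}$. This contradicts Newman's theorem and proves (iv).
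\end{proof}

\subsection{Afterthoughts}\label{afterthoughts}

In neither example can the transitive family be a group of uniformly biLipschitz maps. If $G$ were such a group, the length distance induced by $\sup_{g\in G}d(g(x),g(y))$ would be $G$-invariant and biLipschitz equivalent to $d$, and Berestovski\u\i's theorem would apply.

Le Donne's doubling theorem for surfaces cannot be improved to Ahlfors regularity. To see this, raise the weights instead of lowering them. Given $u_j$, choose a graph $Z$ made of almost minimizing paths between the points of a fine net. We can arrange that $d_v\leq d_j+\eta_j$ for every weight $v\leq u_j+\eps$ that equals $u_j$ on $Z$. Take $S$ and $N$ as in the proof of Proposition \ref{sequence}. Let $\chi$ be given by Lemma \ref{cutoff} for $S$, $Z$, and a set $U$ of area at most $2^{-j}$. Set $u_{j+1}:=u_j+\eps(1-\chi)$, and choose $r_{j+1}\leq r_j^2/2$ as in (b). Lemma \ref{finite} applies with $s'=s$, so the increasing limit $d$ of the $d_j$ is an $L$-homogeneous geodesic distance on $\T$. It satisfies \eqref{estimate}, because $d_j\leq d\leq e^\eps d_j+\sum_{i>j}\eta_i$. The fast decay of $r_j$ gives $|x-y|\leq d(x,y)\leq C_\alpha|x-y|^\alpha$ for every $\alpha<1$, so the Hausdorff dimension is $2$. By the Borel--Cantelli lemma, $u_j(x)\to\infty$ for almost every $x$. At such points the flat area of $B_d(x,\rho)$ is $o(\rho^2)$. Hence every nonempty open set has infinite $2$-dimensional Hausdorff measure.

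Last, Freeman and Le Donne \cite{FLD} conjecture that uniform biLipschitz homogeneity, together with the existence of a quasi-inversion, characterizes the snowflaked boundaries of rank one symmetric spaces among connected locally compact spaces. Theorem \ref{selfsimilar} shows that a dilation in place of the quasi-inversion does not even force the space to be a manifold. Our maps distort distances by bounded factors only, and the construction does not decide that conjecture.

\end{document}
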